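\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Prob{{\bf P}}
\def\eps{\varepsilon}
\def\H{\mathbb{H}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\at}[1]{\langle #1\rangle}

\begin{document}

\title{Loewner chains with a frozen gap and uniqueness of the loop-erasure of planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a planar Brownian path has almost surely exactly one chronological loop-erasure, and that loop-erasing is almost surely continuous at this path for the uniform norm. The proof uses the restriction formula to trap all possible loop-erasures between two Loewner chains driven by Poisson processes. It follows that convergence of loop-erasures to SLE$_2$ holds for every planar walk that converges to Brownian motion, whether or not it is Markovian.
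\end{abstract}

\section{Introduction}

The scaling limit of planar loop-erased random walk was identified in \cite{LSWlesl}. If one erases in chronological order the loops of a simple random walk stopped on leaving a disc, the remaining path converges in law to radial SLE$_2$. One would therefore like to say that SLE$_2$ is what remains of a Brownian path once its loops have been erased. The difficulty is that a Brownian path has no first loop to erase.

There is nevertheless a natural definition, which is up to wording that of Zhan \cite{Z}. For a continuous path $w:[0,T]\to\C$ and a point $z$ of its trace, let
$$\tau(z)=\max\{t: w(t)=z\}.$$
Call a simple arc in the trace \emph{ascending} if $\tau$ increases along it. A \emph{loop-erasure} of $w$ is an ascending arc from $w(0)$ to $w(T)$. The usual loop-erasure of a walk along the edges of a planar graph has this property. This includes polygonal paths, once their self-intersections are declared to be vertices. For a path with infinitely many loops, the definition guarantees neither existence nor uniqueness.

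The reverse operation, adding loops, is well understood. It is shown in \cite{LSWr,LW} that SLE$_2$, decorated with the loops of a Brownian loop-soup that it meets, has the same filling in law as a Brownian path. Sapozhnikov and Shiraishi \cite{SS} proved the corresponding identity for the traces. Recently, Berestycki and Sauzedde \cite{BS} proved it for the parametrized paths, and showed that the resulting coupling is the scaling limit of a random walk together with its loop-erasure.

In the direction of erasing, Zhan \cite{Z} constructed a coupling in which a radial SLE$_2$ is a loop-erasure of a time-reversed Brownian motion. Uniqueness was left open (see the introduction of \cite{SS}). These couplings do not tell whether the simple curve can be read from the Brownian path, or whether it remembers microscopic details of the walk that are lost in the limit. We settle both questions. Let $B$ be a planar Brownian motion started from $0$.

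\begin{theorem}\label{T1}
Almost surely, for every $t>0$, the path $B[0,t]$ has exactly one loop-erasure.
\end{theorem}

We parametrize a loop-erasure $\eta$ of $w$ by letting $\eta\at{s}$ be the first point of $\eta$ that belongs to $w[s,T]$.

\begin{theorem}\label{T2}
Almost surely, the following holds for every $t>0$ such that $B_t\notin B[0,t)$. Let $\gamma$ be the loop-erasure of $B[0,t]$. If continuous paths $w_n$ converge to $B$ uniformly on $[0,t]$, and if $\eta_n$ is a loop-erasure of $w_n$, then $\eta_n\at{\cdot}\to\gamma\at{\cdot}$ uniformly on $[0,t]$.
\end{theorem}

The condition on $t$ holds almost surely at a fixed time, and it holds at every exit time from a domain. The paths $w_n$ may depend on $B$ in an arbitrary way. For instance, the loop-erasures of the polygonal interpolations of $B[0,1]$ converge almost surely, and the limit does not depend on the partitions. In particular, $\gamma$ is a measurable function of $B$.

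\begin{corollary}\label{C3}
Let $\rho$ be the exit time of $B$ from the unit disc $\U$, and let $\gamma$ be the loop-erasure of $B[0,\rho]$. Let $Y_n$ be random polygonal paths, or random finite walks along the edges of graphs embedded in the plane. Suppose that $Y_n$ converges in law to $B[0,\rho]$, for the uniform distance modulo time-change. Then $Y_n$ and its loop-erasure converge jointly in law to $(B[0,\rho],\gamma)$. The time-reversal of $\gamma$ is a radial SLE$_2$ started from a uniform point of the circle.
\end{corollary}

Thus the SLE$_2$ in the coupling of \cite{BS} is determined by the Brownian motion. Convergence in law of the loop-erasure was proved by Yadin and Yehudayoff \cite{YY} for irreducible Markov chains on planar graphs that satisfy an invariance principle. Corollary \ref{C3} needs no Markov property.

Our starting point is the observation on which Werner's paper \cite{W} is built. The probability that a Loewner chain avoids a restriction sample is an exponential functional of a single real process, the gap between the driving point and the image of the root of the sample. Non-intersection can therefore be handled at the level of the driving function, and the procedure can be iterated. In \cite{W} the gap is a Bessel process, and the functional changes its dimension. Here we keep the gap equal to a constant $\eps$, so that the functional becomes an exponential clock. When the clock rings, the chain has hit the Brownian path. We then discard the past of the path and start again.

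This produces a chain driven by a Poisson process with drift, which converges to SLE$_2$ as $\eps\to0$. Each new piece of the chain is hidden from the discarded past by the earlier pieces and by the future of the path, and this prevents every loop-erasure from crossing the chain. With gaps $\eps$ and $-\eps$ we get two barriers, which have the same limiting law and must therefore merge. Comparing an upper and a lower solution that have the same law is a classical way to prove pathwise uniqueness for one-dimensional stochastic differential equations (see \cite[Chapter IX]{RY}). The last-exit decomposition that we use is the continuous form of the Markov property of loop-erased walk, which also underlies \cite{LSWlesl,Z}.

\section{Background}

\subsection{Ascending arcs}\label{Sasc}

The function $\tau$ is one-to-one, and $\{\tau\ge t\}$ is the compact set $w[t,T]$. We will constantly use the fact that
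\begin{equation}\label{avoid}
\hbox{an ascending arc ending at $y$ is disjoint from $w[t,T]$ for all $t>\tau(y)$.}
\end{equation}
Ascending arcs are preserved by homeomorphisms and by increasing time-changes. The ascending arcs of $w[s,T]$ are the ascending arcs of $w$ that start in $w[s,T]$.

We use the notation $\eta\at{t}$ for every ascending arc $\eta$ that meets $w[t,T]$. For $s<t$, the part of $\eta$ between $\eta\at{s}$ and $\eta\at{t}$ is either a point or a subset of $w[s,t]$. Hence, for a loop-erasure, $t\mapsto\eta\at{t}$ is continuous and runs monotonically through $\eta$.

Suppose that $w_n\to w$ uniformly on $[0,T]$, and write $\tau_n$ for the last-visit function of $w_n$. Let $\gamma$ be a loop-erasure of $w$, and let $\eta_n$ be an ascending arc of $w_n$. We say that $(\eta_n)$ \emph{follows} $\gamma$ if, along every subsequence,
\begin{equation}\label{follow}
y_n\in\eta_n \hbox{ and } \tau_n(y_n)\to s \quad\Longrightarrow\quad y_n\to\gamma\at{s}.
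\end{equation}
Note that the left-hand side always implies $y_n\to w(s)$.

If the $\eta_n$ are loop-erasures and follow $\gamma$, then $\eta_n\at{\cdot}\to\gamma\at{\cdot}$ uniformly. Indeed, let $s_n\to s$ and $y_n=\eta_n\at{s_n}$. Along a subsequence, $\tau_n(y_n)\to s'\ge s$, so that $y_n\to\gamma\at{s'}$. But $y_n$ is either $w_n(0)$ or a limit of points of $\eta_n$ at which $\tau_n<s_n$. Along a further subsequence, we thus also have $y_n\to\gamma\at{s''}$ for some $s''\le s$. By monotonicity, the limit is $\gamma\at{s}$.

\subsection{Radial Loewner chains}\label{Sloew}

We lift $\overline\U\setminus\{0\}$ to $\overline\H$ by the map $z\mapsto e^{iz}$. Lifts are denoted by a tilde, and the imaginary part is called the height. For a piecewise continuous real function $W$, the radial Loewner equation reads
\begin{equation}\label{loewner}
\partial_t g_t(z)=\cot\frac{g_t(z)-W_t}{2},\qquad g_0(z)=z.
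\end{equation}
The formula $G_t(e^{iz})=e^{ig_t(z)}$ defines a conformal map from $\U\setminus K_t$ onto $\U$, with $G_t(0)=0$ and $G_t'(0)=e^t$. By Schwarz's lemma, the hull $K_t$ contains a point of modulus at most $e^{-t}$.

A Lipschitz function $W$ generates a simple curve that meets the circle only at its starting point \cite{MR}. Radial SLE$_2$ is obtained when $W/\sqrt2$ is a standard Brownian motion. It is a simple curve $\gamma$ in $\U\cup\{1\}$ that goes from $1$ to $0$ and almost surely misses any other given point \cite{RS,LSWlesl,Larad}. We write $\gamma(t)$ for its Loewner parametrization, and we include $0$ in $\gamma$.

Suppose that $W^n\to W$ uniformly on $[0,t]$, and that $W$ generates such a simple curve $\gamma$. By continuous dependence for the Loewner equation, $(G^n_t)^{-1}\to G_t^{-1}$ locally uniformly in $\U$. Moreover, the flows up to time $t$ are eventually defined, and converge uniformly, on each compact subset of $\overline\U\setminus\gamma[0,t]$. In particular, $K^n_t$ eventually lies in any given neighborhood of $\gamma[0,t]$.

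Let $\Gamma$ be a path that starts at $x\in\R$, then stays in $\H$, and has height tending to infinity. A point is \emph{to the right} of $\Gamma$ if it can be joined to $(x,\infty)$ in $\overline\H\setminus\Gamma$. It is \emph{to the left} of $\Gamma$ if it can be joined to $(-\infty,x)$ in this set. No point is both, even if $\Gamma$ is not simple.

\subsection{Excursions and restriction}

Run a Brownian motion from $0$ until it hits the unit circle, rotate it so that it ends at $1$, and reverse time. We call the resulting path $X:[0,T]\to\overline\U$, or a time-change of it, an \emph{excursion}. It goes from $1$ to $0$, and stays in $\U\setminus\{0\}$ in between. By the skew-product decomposition, its lift from $0$ is a time-change of the process whose real part is a Brownian motion and whose height is an independent three-dimensional Bessel process.

Let $\beta$ be a deterministic simple curve in $\U$ that grows from a boundary point other than $1$. Let $W$ be its driving function, and put $O_t=g_t(0)$. The probability that $X$ avoids $\beta[0,t]$ is the ratio of the Poisson kernels of $\U\setminus\beta[0,t]$ and of $\U$, which is $|G_t'(1)|$. Differentiating (\ref{loewner}) gives
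\begin{equation}\label{restr}
\Prob[X\cap\beta[0,t]=\emptyset]=g_t'(0)
=\exp\left(-\int_0^t\frac{ds}{2\sin^2((W_s-O_s)/2)}\right).
\end{equation}
This is the radial form, for the exponent $1$, of the identity used in \cite[Section 3]{W}.

Let $\sigma_t$ be the last time at which $X$ is in $\beta[0,t]\cup\{1\}$. Apply the strong Markov property to the reversed path when it leaves $\U\setminus\beta[0,t]$, and use conformal invariance. This gives the \emph{last-exit decomposition}: the path $G_t(X[\sigma_t,T])$, rotated so as to start at $1$, is an excursion independent of $X[0,\sigma_t]$. In particular, conditionally on the event in (\ref{restr}), $e^{-iO_t}G_t(X)$ is an excursion.

\section{Freezing the gap}\label{Sgap}

Fix $\eps\in(0,1)$, and let $\beta$ be the simple curve driven by
$$W_t=\eps-t\cot(\eps/2).$$
By (\ref{loewner}), $O_t=-t\cot(\eps/2)$, so that $W_t-O_t=\eps$ at all times. Let $S$ be the first $t$ for which $\beta(t)$ belongs to the trace of $X$. By (\ref{restr}), $S$ is exponential with parameter
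$$\lambda=\frac1{2\sin^2(\eps/2)}.$$

\begin{lemma}\label{Lstep}
Almost surely, $X$ visits $\beta(S)$ only once. The image under $e^{-iW_S}G_S$ of the part of $X$ after this visit is an excursion independent of $S$.
\end{lemma}

\begin{proof}
Stop the reversed path at a rational time before its end. The first point of $\beta$ on the stopped path, if there is one, is polar for the remainder. Hence $\beta(S)$ is not visited both before and after a rational time, and the first claim follows.

Put $S^{(n)}=2^{-n}\lceil 2^nS\rceil$. The event $\{S^{(n)}=t\}$, and the value of $S$ on this event, are determined by $X[0,\sigma_t]$. By the last-exit decomposition, $G_{S^{(n)}}(X[\sigma_{S^{(n)}},T])$, rotated so as to start at $1$, is an excursion independent of $S$. As $n\to\infty$, we have $\sigma_{S^{(n)}}\downarrow\sigma_S$. Also, $|G_{S^{(n)}}-G_S|\to0$ uniformly on $\U\setminus\beta[0,S^{(n)}]$, because the slit $G_S(\beta[S,S^{(n)}])$ shrinks to a point. These excursions therefore converge uniformly, modulo time-change, to $e^{-iW_S}G_S(X[\sigma_S,T])$.
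\end{proof}

We now apply the same construction to the new excursion, and so on, and we compose the conformal maps. The successive durations are independent exponential variables. They are the holding times of a Poisson process $N$ of rate $\lambda$. The Loewner chain that we obtain is a function of $X$, and it is driven by
\begin{equation}\label{drive}
W_t=O_t+\eps,\qquad\hbox{where now}\quad O_t=\eps N_t-t\cot(\eps/2).
\end{equation}
Between jumps, $O$ follows the flow (\ref{loewner}). At a jump, it moves to the position that $W$ has just left. We call this chain the \emph{right fence}. Its properties are the following.

\begin{itemize}
\item[(a)] The hull is made of simple arcs $\beta_1,\beta_2,\ldots$, grown one after the other. The arc $\beta_k$ starts from its \emph{base}, which is on the circle or on an earlier arc, and is otherwise disjoint from these sets. It ends at its \emph{tip} $z_k=X(t_k)$, where $0=t_0<t_1<\cdots$. The time $t_k$ is the only time in $[t_{k-1},T]$ at which $X$ is on $\beta_k$.

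\item[(b)] For each fixed $q>0$, the image of $X[t_{N_q},T]$ under $e^{-iO_q}G_q$ is an excursion. This follows from Lemma \ref{Lstep} for the completed arcs, and from the conditional statement after (\ref{restr}) for the current one.

\item[(c)] As $\eps\to0$, both $O$ and $W$ converge in law to $\sqrt2$ times a Brownian motion. Indeed, $O$ is a L\'evy process with jumps of size $\eps$, and $O_1$ has mean $\lambda(\eps-\sin\eps)\to0$ and variance $\lambda\eps^2\to2$.

\item[(d)] Almost surely, no base is a tip, so that the tips remain leaves of the hull. Indeed, let $\theta\in(0,2\pi)$ be the position relative to $W$ of the image of an existing tip. Between jumps, $\theta'=\cot(\theta/2)+\cot(\eps/2)$. The next arc is based at this tip only if $\theta=\eps$ just before the next jump. This happens for at most one value of the holding time.
\end{itemize}

The \emph{left fence} is built from the same path $X$, with $-\eps$ in place of $\eps$. All statements about the right fence have mirror images for it.

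\section{The loop-erasure of an excursion}

\subsection{Existence}

We first recover the existence theorem of \cite{Z}, in the form that we need.

\begin{lemma}\label{Lex}
Let $(X,W)$ be a subsequential limit in law, as $\eps\to0$, of the excursion and the driving function of one of its fences. Then the SLE$_2$ curve $\gamma$ driven by $W$ is a loop-erasure of $X$. For each rational $q>0$, the image of $X[\tau(\gamma(q)),T]$ under $e^{-iW_q}G_q$ is an excursion.
\end{lemma}

\begin{proof}
Let $Z$ be the time-reversal of $X$. Let $Z^q$ be the time-reversal of the excursion in (b), with its Brownian clock, and put $f(z)=G_q^{-1}(e^{iO_q}z)$. For all $u$ smaller than the lifetime of $Z^q$,
\begin{equation}\label{clock}
Z\left(\int_0^u|f'(Z^q_v)|^2dv\right)=f(Z^q_u).
\end{equation}
The laws of $Z$ and $Z^q$ do not depend on $\eps$. By passing to a further subsequence and using Skorokhod's representation, we may assume that $Z$, $W$ and all the $Z^q$ with rational $q$ converge almost surely. The maps $f$ then converge locally uniformly in $\U$, so that (\ref{clock}) holds in the limit.

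The limiting map $f$ sends $\U$ onto $\U\setminus\gamma[0,q]$, and extends continuously to the circle with $f(1)=\gamma(q)$. Hence a final segment of $X$ starts at $\gamma(q)$ and never returns to $\gamma[0,q]$, and its image under $f^{-1}$ is an excursion.

Since the trace of $X$ is closed, it contains $\gamma$. For each $s$, the closed set $X[\tau(\gamma(s)),T]$ contains $\gamma(q)$ for all rational $q>s$. It therefore contains all of $\gamma$ after time $s$, and $\gamma$ is ascending.
\end{proof}

By (c), such limits exist. Thus almost every excursion has a loop-erasure.

\subsection{Hiding}\label{Shide}

Say that the right fence is \emph{regular} up to time $t$ if the flows of $\pm\pi$ are defined up to time $t$, and
$$g_s(-\pi)<O_s<W_s<g_s(\pi)\qquad\hbox{for all }s\le t.$$
Let $\tilde\beta_k$ be the lift of $\beta_k$ that grows at $W$, rather than at a translate $W+2\pi m$. Let $\Lambda_t$ be the union of these lifts grown by time $t$.

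Suppose that the fence is regular up to time $t$. By induction, each of these lifts is based on $(-\pi,\pi)$ or on an earlier one. A real base is positive, because $W_s>O_s\ge g_s(0)$. Hence $\Lambda_t$ is a finite forest with roots in $(0,\pi)$, and it reaches height $t$. Joining a highest point to its root and using (d), we see that
\begin{equation}\label{wall}
\begin{array}{c}
\hbox{$\Lambda_t$ contains an arc from $(0,\pi)$ to height $t$}\\
\hbox{that contains no tip below height $t$.}
\end{array}
\end{equation}

Suppose now that the driving functions of a sequence of right fences, with $\eps\to0$, converge locally uniformly to that of an SLE$_2$ curve $\gamma$. By Section \ref{Sloew}, the fences are eventually regular up to time $t$. Each tree of $\Lambda_t$ is then close to one of the disjoint lifts of $\gamma[0,t]$. Because of the position of its root, this must be the lift from $0$. Thus
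\begin{equation}\label{close}
\hbox{$\Lambda_t$ eventually lies in any given neighborhood of $\tilde\gamma[0,t]$.}
\end{equation}

The following lemma is the main step. It is deterministic, and so it applies to all ascending arcs at once.

\begin{lemma}\label{Lhide}
Suppose that the right fence is regular up to time $t$. Let $\eta$ be an ascending arc of $X$ that starts at $1$. Then its lift $\tilde\eta$ from $0$ can meet $\Lambda_t$ only at tips.
\end{lemma}

\begin{proof}
We show by induction on $k\le N_t+1$ that $\tilde\eta$ avoids $\tilde\beta_k\setminus\{\tilde z_k\}$. For $k=1$, the path $X$ does not visit $\beta_1\setminus\{z_1\}$ at all.

Assume the claim up to $k\le N_t$. Let $P_k$ be the arc of the forest that goes from a root to $\tilde z_k$. By (d), it contains no other tip. Let $\Gamma_k$ be $P_k$ followed by the lift of $X[t_k,T)$ from $\tilde z_k$.

We first check that
\begin{equation}\label{right}
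\hbox{the points of $\tilde\beta_{k+1}$ other than its base and tip are to the right of $\Gamma_k$.}
\end{equation}
Let $s$ be the time of the $k$-th jump, and apply $g_s$. The lift of $X[t_k,T)$ becomes a path that touches $\R$ only at $O_s$. The arc $\tilde\beta_{k+1}\setminus\{\tilde z_{k+1}\}$ becomes an arc from $O_s+\eps$ that is disjoint from this path. Follow this arc almost down to its base, move just above the segment $[O_s+\eps,g_s(\pi)]$, and end at $g_s(\pi)$. The preimage of this route reaches $\pi$ without meeting $\Gamma_k$. This proves (\ref{right}).

Suppose that $\tilde\eta$ contains a point $\tilde y\ne\tilde z_{k+1}$ of $\tilde\beta_{k+1}$. This point is not the base, because the base is either a positive real number or a point excluded by the induction hypothesis. By (a), $\tau(y)<t_k$. By (\ref{avoid}) and the induction hypothesis, the part of $\tilde\eta$ from $0$ to $\tilde y$ avoids $\Gamma_k$. Since the root of $P_k$ is positive, $\tilde y$ is to the left of $\Gamma_k$. This contradicts (\ref{right}).
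\end{proof}

\subsection{Using both fences}

\begin{proposition}\label{Puniq}
Almost surely, $X$ has exactly one loop-erasure $\gamma$. It is a measurable function of $X$, and it is a radial SLE$_2$. As $\eps\to0$, the driving functions of both fences converge in probability, locally uniformly, to that of $\gamma$.
\end{proposition}

\begin{proof}
Fix $z\in\H$. Let $p$ be the probability that $z$ is to the right of the lift from $0$ of a radial SLE$_2$. The probability that it is to the left is $1-p$. Let $A^+_\eps$ be the event that, for some integers $0<h<t$:
\begin{itemize}
\item the right fence is regular up to time $t$;
\item some path $\alpha$ of height at most $h$ joins $z$ to $\pi$ in $\overline\H\setminus\Lambda_t$;
\item after it first reaches height $t$, the lift of $X$ stays above height $h$.
\end{itemize}
On this event, let $\eta$ be any loop-erasure of $X$. By (\ref{wall}) and Lemma \ref{Lhide}, $\tilde\eta$ cannot meet $\alpha$ before it reaches height $t$. Since $\eta$ is ascending, the third condition shows that it cannot meet $\alpha$ afterwards. Hence, on $A^+_\eps$, the point $z$ is to the right of the lifts of all loop-erasures.

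Let $\delta>0$. Choose $h$ such that, with probability at least $p-\delta$, some path of height at most $h$ joins $z$ to $\pi$ and avoids the lifted SLE$_2$. Then choose $t$ such that the third condition has probability at least $1-\delta$. By (c), Skorokhod's representation and (\ref{close}), the first two conditions hold with probability at least $p-2\delta$ for small $\eps$. Thus
$$\liminf_{\eps\to0}\Prob[A^+_\eps]\ge p.$$
In the same way, the left fence gives events $A_\eps^-$ with $\liminf\Prob[A^-_\eps]\ge1-p$, on which $z$ is to the left of the lifts of all loop-erasures.

Since a loop-erasure exists, $A^+_\eps$ and $A^-_\eps$ are almost surely disjoint. The probability of their union therefore tends to $1$. So, almost surely, each $z$ with rational coordinates is either to the right of all lifted loop-erasures or to the left of all of them. A simple curve is the common boundary of its two sides, and uniqueness follows.

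In any limit $(X,W)$ as in Lemma \ref{Lex}, the conditional law of $W$ given $X$ must now be a point mass. Hence $W=F(X)$ for a measurable function $F$, which depends neither on the subsequence nor on the side. If $W^\eps$ is the driving function of a fence, then $(X,W^\eps)\to(X,F(X))$ in law. Approximating $F$ in probability by continuous functions, we get $W^\eps\to F(X)$ in probability.
\end{proof}

Fix a sequence $\eps_j\to0$ along which both driving functions converge almost surely. The fences then confine paths to a thin corridor around $\gamma$, in the following sense.

\begin{lemma}\label{Lcorr}
Almost surely, for every $y\in\U\setminus\gamma$ and every $h>0$, there exist a neighborhood $V$ of $y$, an index $j$ and a time $t$ with these properties. Both fences of index $j$ are regular up to time $t$. Their forests at time $t$ contain compact sets $C^+$ and $C^-$ without tips, such that every path of height at most $h$ in $\overline\H$ from $0$ to a lift of a point of $V$ meets $C^+\cup C^-$.
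\end{lemma}

\begin{proof}
Let $V\subset\U\setminus\gamma$ be a closed disc around $y$, and let $\alpha$ join $y$ to $-1$ in $\overline\U\setminus\gamma$. Increase $h$ so that the lifts of $V\cup\alpha$ have height at most $h$, and put $t=h+2$. For large $j$, both fences are regular up to time $t$, and their hulls at time $t$ avoid $V\cup\alpha$. Let $C^+$ and $C^-$ be the arcs given by (\ref{wall}) and its mirror image, stopped at height $h+1$.

A path that contradicts the claim could be continued, above $V\cup\alpha$, to an odd multiple of $\pi$, while staying at height at most $h$ and avoiding $C^+\cup C^-$. This is impossible, because these arcs start in $(0,\pi)$ and in $(-\pi,0)$.
\end{proof}

Together with Lemma \ref{Lhide}, this shows that, almost surely,
\begin{equation}\label{partial}
\hbox{every ascending arc of $X$ that starts at $1$ is an initial part of $\gamma$.}
\end{equation}

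\begin{lemma}\label{Lcross}
Almost surely, for every rational $q>0$, the path $X$ visits both local sides of $\gamma$ at $\gamma(q)$ arbitrarily soon after time $\tau(\gamma(q))$.
\end{lemma}

\begin{proof}
Let $E^+$ and $E^-$ be the events that $\tilde X$ is to the right, respectively to the left, of $\tilde\gamma$ at arbitrarily small times. No initial segment of $X$ is contained in a simple arc, so $\Prob[E^+\cup E^-]=1$. By symmetry, each event has probability at least $1/2$.

Keep an initial segment of $X$ and resample the remainder. Both remainders stay away from $1$, so the two paths have the same ascending arcs near $1$. By (\ref{partial}), their loop-erasures agree near $1$. Thus $E^+$ and $E^-$ are almost surely determined by any initial segment of $\tilde X$. By Blumenthal's zero-one law, both have probability one.

It remains to apply this to the excursion in Lemma \ref{Lex}, whose loop-erasure is the image of the part of $\gamma$ after time $q$.
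\end{proof}

\subsection{Perturbed paths}

The same fences also stop the ascending arcs of paths close to $X$.

\begin{proposition}\label{Pstab}
Almost surely, the following holds for all $x\in\gamma\setminus\{0,1\}$. Suppose that $w_n\to X$ uniformly on $[0,T]$. Let $\eta_n$ be an ascending arc of $w_n$ whose first point $x_n$ satisfies $\tau_n(x_n)\to\tau(x)$. Then $(\eta_n)$ follows $\gamma$.
\end{proposition}

\begin{proof}
After small translations, we may assume that $w_n(T)=0$. We have $x_n\to x$, and $\eta_n\subset\U$ for large $n$. Let $\tilde x\in\tilde\gamma$ be the lift of $x$, and lift $\eta_n\setminus\{0\}$ from a point $\tilde x_n\to\tilde x$.

\medbreak\noindent{\bf Adjusting the fence.}
Fix $j$ and $t$ such that the right fence of index $j$ is regular up to time $t$. We claim that each compact subset of $\Lambda_t$ without tips is avoided by $\tilde\eta_n$ for large $n$.

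Put $t^n_0=0$, and define the following for $k=1,\ldots,N_t+1$. Run along $\beta_k$, then along the segment from $z_k$ to $w_n(t_k)$, and stop at the first point $z^n_k$ that belongs to $w_n[t^n_{k-1},T]$. Let $\beta^n_k$ be the path travelled strictly before stopping, and let $t^n_k=\tau_n(z^n_k)$. By induction on $k$, property (a) shows that these objects are well defined for large $n$, that $z^n_k\to z_k$, and that $t^n_k\to t_k$. It also shows that every compact part of $\beta_k\setminus\{z_k\}$ is eventually contained in $\beta^n_k$.

Lift $\beta^n_k$ along $\tilde\beta_k$. It suffices to prove, by induction on $k$, that $\tilde\eta_n$ avoids $\tilde\beta^n_k$ for large $n$. This is clear for $k=1$. Assume it up to $k$, and suppose that $\tilde y_n\in\tilde\eta_n\cap\tilde\beta^n_{k+1}$ for infinitely many $n$. Then
$$\tau_n(x_n)\le\tau_n(y_n)<t^n_k.$$
If $t_k\le\tau(x)$, this forces $\tau_n(y_n)\to t_k$ and $y_n\to z_k$. That is impossible, since $z_k\notin\beta_{k+1}$.

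So $t_k>\tau(x)$. By (\ref{avoid}) and Lemma \ref{Lhide}, the part of $\tilde\gamma$ from $0$ to $\tilde x$ avoids the path $\Gamma_k$ of that lemma. Hence $\tilde x$ is to the left of $\Gamma_k$. Define $\Gamma^n_k$ by following $P_k$, with $\tilde\beta_k$ replaced by $\tilde\beta^n_k$, and then the lift of $w_n$ from time $t^n_k$ until $w_n$ next hits $0$. Every compact set disjoint from $\Gamma_k$ is eventually disjoint from $\Gamma^n_k$. Therefore $\tilde x_n$ is to the left of $\Gamma^n_k$ for large $n$. By (\ref{avoid}) and the induction hypothesis, so is $\tilde y_n$.

On the other hand, by (\ref{right}), a fixed point of $\tilde\beta_{k+1}$ other than its base and tip is eventually to the right of $\Gamma^n_k$. For large $n$, the set $\tilde\beta^n_{k+1}$ without its base is connected, contains this point, and is disjoint from $\Gamma^n_k$. It is thus entirely to the right of $\Gamma^n_k$. Finally, $\tilde y_n$ is not the base, which is either real or excluded by the induction hypothesis. This contradiction proves the claim. The mirror claim holds for the left fence.

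\medbreak\noindent{\bf The arcs stay close to $\gamma$.}
Suppose that $y_n\in\eta_n$ converges along a subsequence to $y\notin\gamma$. Then $y\in X[\tau(x),T]\subset\U$ and $y\ne0$. If $X$ is close enough to $0$ at some time, then $|X|<|y|/2$ at all later times. Since $\eta_n$ is ascending, the heights of $\tilde\eta_n$ up to $\tilde y_n$ are therefore bounded uniformly in large $n$.

Follow $\tilde\gamma$ from $0$ to $\tilde x$, then the segment to $\tilde x_n$, and then $\tilde\eta_n$ to $\tilde y_n$. These paths have height at most some $h$. Take $C^+$ and $C^-$ from Lemma \ref{Lcorr}. By Lemma \ref{Lhide} and the claim above, the paths avoid $C^+\cup C^-$ for large $n$, which is a contradiction. Hence $\eta_n$ eventually lies in any given neighborhood of $\gamma$.

\medbreak\noindent{\bf The arcs do not run ahead.}
Let $y_n\in\eta_n$ with $\tau_n(y_n)\to s$. Then $y_n\to y=X(s)$, and we have just seen that $y\in\gamma$. Since $\tau(x)\le s\le\tau(y)$, the points $x$, $\gamma\at{s}$ and $y$ occur in this order along $\gamma$, possibly with ties.

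Suppose that $y\ne\gamma\at{s}$. Choose a rational $q$ such that $\gamma(q)$ is strictly between these two points, so that $\tau(\gamma(q))>s$. Use a homeomorphism of the plane to straighten $\gamma$ into a horizontal segment. By Lemma \ref{Lcross}, there are times $\tau(\gamma(q))<u<v$ such that $X[u,v]$ has its endpoints on opposite sides of this segment and lies strictly between the vertical lines through $x$ and $y$.

The part of $\eta_n$ from $x_n$ to $y_n$ lies in thinner and thinner horizontal strips around the segment. It must therefore meet $w_n[u,v]$ for large $n$. Since $\tau_n(y_n)\to s<u$, this contradicts (\ref{avoid}). We have proved (\ref{follow}).
\end{proof}

\section{Brownian motion and random walks}

\subsection{Fixed times}

Fix $q>0$. Call $c\in(0,q)$ a cut time if $B[0,c]\cap B(c,q]=\emptyset$. We use Burdzy's theorem that, almost surely, there are cut times arbitrarily close to $0$ (\cite{Bu}, see also \cite{Lacut}). Recall also that $B$ never returns to $0$.

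\begin{proposition}\label{Pfix}
Almost surely, $B[0,q]$ has a loop-erasure $\gamma_q$ with the following property. If $w_n\to B$ uniformly on $[0,q]$, and $\eta_n$ is an ascending arc of $w_n$ that starts at $w_n(0)$, then $(\eta_n)$ follows $\gamma_q$. In particular, every ascending arc of $B[0,q]$ that starts at $0$ is an initial part of $\gamma_q$.
\end{proposition}

\begin{proof}
For rational $r\in(0,|B_q|)$, let $\ell_r$ be the last time before $q$ at which $|B|=r$. Given $B_q=y$, the reversed path is a Brownian bridge from $y$ to $0$, and it hits the circle of radius $r$ strictly before its lifetime. Its law up to this hitting time is therefore absolutely continuous with respect to that of Brownian motion from $y$ stopped on the circle.

Map the exterior of the circle in the Riemann sphere onto $\U$ by a M\"obius map that sends $y$ to $0$ and $B_{\ell_r}$ to $1$. The image of $B[\ell_r,q]$ is, up to time-change, absolutely continuous with respect to an excursion. Hence, almost surely and for all such $r$, the path $B[\ell_r,q]$ has a unique loop-erasure, and the conclusion of Proposition \ref{Pstab} holds for it.

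Let $c$ be a cut time, and choose $r$ such that $\ell_r<c$. The loop-erasure of $B[\ell_r,q]$ passes through $B_c$, because $B[0,c]\cap B[c,q]=\{B_c\}$. Its part after $B_c$ is a loop-erasure $\gamma^{(c)}$ of $B[c,q]$. Proposition \ref{Pstab}, applied to a constant sequence, shows that $B[c,q]$ has no other one. The arcs $\gamma^{(c)}$ therefore increase as $c\downarrow0$, and what is added to $\gamma^{(c)}$ lies in $B[0,c]$. Their union, together with $0$, is a loop-erasure $\gamma_q$ of $B[0,q]$.

We now check (\ref{follow}). If $s=0$, then $y_n\to0=\gamma_q\at{0}$. If $s>0$, choose a cut time $c<s$ and $r$ as above, and put $x_n=\eta_n\at{c}$. This point is defined for large $n$, and it belongs to $w_n[0,c]\cap w_n[c,q]$. Hence $x_n\to B_c$. Since $B_c$ is not visited during $(c,q]$, we also have $\tau_n(x_n)\to c$. Apply Proposition \ref{Pstab} to $w_n[\ell_r,q]$ and to the part of $\eta_n$ after $x_n$. This gives $y_n\to\gamma_q\at{s}$.
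\end{proof}

\subsection{All times}

We work on the almost sure event that Proposition \ref{Pfix} holds for all rational $q>0$. Let $t>0$ be arbitrary.

\begin{proof}[Proof of Theorem \ref{T1}]
For rational $q<t$, let $\zeta_q$ be the arc $\gamma_q$ stopped at its first point in $B[q,t]$. The last-visit functions of $B[0,q]$ and $B[0,t]$ agree off $B[q,t]$. Hence $\zeta_q$ is an ascending arc of $B[0,t]$. For the same reason, Proposition \ref{Pfix} shows that every ascending arc of $B[0,t]$ that starts at $0$ and meets $B[q,t]$ begins with $\zeta_q$. The remainder of such an arc lies in $B[q,t]$.

It follows that the arcs $\zeta_q$ increase as $q\uparrow t$, and that their union, together with $B_t$, is a loop-erasure $\gamma$ of $B[0,t]$. It also follows that $\eta\at{q}=\gamma\at{q}$ for every loop-erasure $\eta$ and every rational $q<t$. By continuity, $\eta=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
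By Section \ref{Sasc}, it suffices to check (\ref{follow}). If $s=t$, then $y_n\to B_t=\gamma\at{t}$. Suppose that $s<t$. Since $B_t\notin B[0,s]$, there is a rational $q\in(s,t)$ such that $B[q,t]\cap B[0,s]=\emptyset$.

For large $n$, the part of $\eta_n$ up to $y_n$ is an ascending arc of $w_n[0,q]$, with unchanged last-visit times. Proposition \ref{Pfix} gives $y_n\to\gamma_q\at{s}$. The part of $\gamma_q$ up to $\gamma_q\at{s}$ lies in $B[0,s]$, and so it avoids $B[q,t]$. It is therefore an initial part of $\gamma$, again with unchanged last-visit times. Thus $\gamma_q\at{s}=\gamma\at{s}$.
\end{proof}

\subsection{Discrete models}

\begin{proof}[Proof of Corollary \ref{C3}]
By Skorokhod's representation, we may assume that $Y_n$, suitably reparametrized, converges to $B$ uniformly on $[0,\rho]$ almost surely. Theorem \ref{T2} applies at time $\rho$, and gives the joint convergence.

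To identify the law of $\gamma$, take for $Y_n$ the simple random walk on $n^{-1}\mathbb{Z}^2$, started from $0$ and stopped on the unit circle. By \cite[Theorem 1.1]{LSWlesl}, the time-reversal of its loop-erasure converges in law to radial SLE$_2$ started from a uniform point.
\end{proof}

Planarity enters the argument through Lemma \ref{Lhide}, where the future of the path separates the two sides of a fence. We make no claim about walks whose edges may cross without creating a loop, nor about the corresponding question in three dimensions.

\end{document}
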